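\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{convent}{Conventions}
\def\smsh{\wedge}
\def\R{\mathbb R}
\def\bS{\mathbb S}
\def\cal{\mathcal}
\newcommand{\BP}[1]{BP\langle #1\rangle}

\begin{document}
\title{On the Embedding Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The {\it embedding conjecture} predicts that every closed smooth $n$-manifold embeds in $\R^{2n-\alpha(n)+1}$, where $\alpha(n)$ is the number of ones in the binary expansion of $n$. We prove it for a set of dimensions of positive lower density, and for all closed almost complex manifolds. In every even dimension we come within three of the conjectured bound. The proof uses Real bordism and Wilson's splitting theorem to gain one dimension for each binary digit.
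\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An embedding of a manifold in the sphere decomposes the sphere into a tubular neighborhood and a complement. Klein and Peter \cite{KP} extract a {\it fake wedge} from this decomposition, and they propose to construct embeddings by reversing the process (see also \cite{Kl}). The purpose of this paper is to address the existence question behind that proposal: which Euclidean spaces contain every closed $n$-manifold?

The expected answer is classical. Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. The {\it embedding conjecture} asserts that every closed smooth $n$-manifold embeds smoothly in $\R^{2n-\alpha(n)+1}$.

\begin{ex}\label{sharp}
Write $n$ as a sum of distinct powers $2^i$ and let $M$ be the product of the corresponding projective spaces $\R P^{2^i}$. The normal Stiefel--Whitney class $\bar w_{n-\alpha(n)}(M)$ is non-zero, so $M$ does not embed in $\R^{2n-\alpha(n)}$.
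\end{ex}

Massey \cite{Ma} showed that Stiefel--Whitney classes give no further obstruction. The conjecture is Whitney's theorem when $\alpha(n)=1$, and the work of Haefliger and Hirsch \cite{HH} deals with $\alpha(n)=2$ for $n>4$. Thomas \cite{Th} gave sufficient conditions for embedding in $\R^{2n-2}$, and R.~Brown \cite{Br} proved the conjecture up to cobordism. The parallel statement for immersions was proved by Cohen \cite{Co1}, completing a program of E.~Brown and Peterson. The embedding problem has remained open; see the survey \cite{Co2}.

\begin{bigthm}\label{A}
Let $n$ be even, and suppose that $2^N\le n\le \frac{10}{9}(2^N-1)$ for some $N$. Then every closed smooth $n$-manifold embeds smoothly in $\R^{2n-\alpha(n)+1}$.
\end{bigthm}

These dimensions have lower density $1/18$, and in each of them the result is optimal by Example \ref{sharp}. There is no assumption on orientability or on the fundamental group. In the remaining even dimensions we have

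\begin{bigthm}\label{B}
If $n$ is even, every closed smooth $n$-manifold embeds smoothly in $\R^{2n-\alpha(n)+4}$.
\end{bigthm}

A complex structure removes the numerical restriction in Theorem \ref{A}.

\begin{bigthm}\label{C}
The embedding conjecture holds for every closed stably almost complex manifold of even dimension. In particular, it holds for all closed complex manifolds and all closed symplectic manifolds.
\end{bigthm}

\begin{rem}
We do not prove the conjecture in full. Our method sees the digits of $n+1$, and for odd $n$ the bound in Theorem \ref{B} becomes $2n-\alpha(n+1)+5$. This is weak when the expansion of $n$ ends in a long string of ones. The proofs do not use Cohen's theorem or Brown--Gitler spectra.
\end{rem}

\subsection*{One dimension for each digit}
Let $G$ be the group of order two, $\sigma$ its sign representation, and $\rho=1+\sigma$. From now on a {\it spectrum} is a spectrum with $G$-action, and $MU$ is the Real bordism spectrum, on which $G$ acts by conjugation. Call a spectrum $X$ of finite type {\it spacelike} if there is an equivalence of $MU$-modules $MU\smsh X\simeq MU\smsh Z$ for some based $G$-space $Z$. Finite wedges and smash products of spacelike spectra are spacelike.

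Fix an integer $d>0$; in the applications $d=n+1$. Set
\[
\Pi_\lambda(X)=\pi_{d-1}\bigl((S^{(d-\lambda)\sigma}\smsh X)_{hG}\bigr)^\wedge_2 .
\]
The inclusion $a\colon S^0\to S^\sigma$ induces {\it restriction} maps $\Pi_\lambda(X)\to\Pi_{\lambda-1}(X)$. We have $\Pi_\lambda(S^\sigma\smsh X)=\Pi_{\lambda-1}(X)$, and $\Pi_\lambda(X)=0$ if $X$ is $\lambda$-connective.

A {\it tail} of $d$ is its remainder on division by a power of two. Let $q>0$ be a tail and put $j=\alpha(q)$. For $0\le t<j$, let $q_t$ be the tail obtained by deleting the $t$ leading ones of $q$, and put
\[
\lambda_t=2q_t+t .
\]
Then $2q=\lambda_0>\lambda_1>\dots>\lambda_{j-1}>j$.

\begin{bigthm}\label{D}
Let $Q_{j-1}\to\dots\to Q_0\to Q_{-1}=*$ be a tower of spectra in which the fiber of $Q_t\to Q_{t-1}$ is the smash product of $S^{t\sigma}$ with a spacelike spectrum. Suppose given $x_t\in\Pi_{\lambda_t}(Q_t)$ for $0\le t<j$, such that $x_t$ and $x_{t+1}$ have the same image in $\Pi_{\lambda_{t+1}}(Q_t)$. Then $x_{j-1}$ restricts to zero in $\Pi_j(Q_{j-1})$.

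In particular, $\Pi_{2q}(X)\to\Pi_{\alpha(q)}(X)$ is zero for every spacelike spectrum $X$.
\end{bigthm}

By Haefliger's theorem \cite{Ha}, the obstruction to embedding $M$ in $\R^{2n+1-j}$ lies in $\Pi_j(C)$, where $C$ is a Thom spectrum over the pair $(M\times M,\Delta)$. When $M$ is stably almost complex, $C$ is spacelike, and this gives Theorem \ref{C}. In general the bundle in question has a Real structure only along the diagonal. We show that the obstruction to extending this structure is annihilated, in a range, by a controlled power of $a$. This allows us to replace $C$ by a tower as in Theorem \ref{D}.

\begin{convent}
Equivariant spectra are taken in the Borel sense: an equivalence is an equivariant map which is an equivalence of underlying spectra. We write $[X,Y]$ for equivariant homotopy classes and $K^V(X)=[X,S^V\smsh K]$. The sphere spectrum is $\bS$, and $H$ is the mod $2$ Eilenberg--Mac\,Lane spectrum, so that $H^*$ is Borel cohomology. Spectra are localized at $2$. A spectrum is {\it $k$-connective} if its underlying homotopy groups vanish below degree $k$, and $\tau_{<k}$, $\tau_{\ge k}$ denote Postnikov truncations and connective covers. Spectra of finite type are bounded below. For parametrized spectra these notions are fiberwise. Powers are smash powers.
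\end{convent}

\section{Proof of Theorem \ref{D}}

In this section all spectra are completed at $2$.

\subsection*{Real bordism}
Let $BP$ and $\BP{r}$ be the Real Brown--Peterson spectrum and its truncations, with $\BP{-1}=H$ and $\BP{\infty}=BP$. We use the following facts, for which see Hu and Kriz \cite{HK}, Hu \cite{Hu}, and the account in \cite{GM}.
\begin{itemize}
\item $MU$ is a commutative ring spectrum with Thom isomorphisms for Real vector bundles. It has cells $S^{k\rho}$, $k\ge0$, with one each for $k=0,1$. The module $MU\smsh MU$ is the corresponding wedge of modules $S^{k\rho}\smsh MU$, and similarly for $MU\smsh(\mathbb CP^\infty\times\dots\times\mathbb CP^\infty)_+$. The spectrum $MU$ is a wedge of spectra $S^{k\rho}\smsh BP$, with the unit in the bottom summand.
\item Each class in the underlying group $BP_{2k}$ comes from an equivariant map $S^{k\rho}\to BP$. With $v_0=2$, there are cofiber sequences of $MU$-modules
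\begin{equation}\label{bock}
S^{(2^r-1)\rho}\smsh\BP{r}\xrightarrow{\ v_r\ }\BP{r}\to\BP{r-1}.
\end{equation}
\item We have $a^{2^{i+1}-1}v_i=0$. Let $u\in H^{\sigma-1}(S^0)$ be the orientation class. In the homotopy fixed point spectral sequence, $u^{2^i}$ survives until it supports $d_{2^{i+1}-1}(u^{2^i})=a^{2^{i+1}-1}v_i$.
\item For $0\le r\le\infty$, the resulting $E_\infty$-term for $\BP{r}^\star(S^0)$ is spanned by monomials $a^hu^Nv^I$, with $h\ge 0$ and $N\in\mathbb Z$, of two kinds. In the first, $v^I=1$ and $2^{r+1}$ divides $N$ (so $N=0$ if $r=\infty$); all of these are non-zero. In the second, the least index $e\ge0$ occurring in $v^I$ satisfies $2^{e+1}\mid N$ and $h\le 2^{e+1}-2$.
\end{itemize}

For $0\le i<\infty$ let $R_i=S((2^{i+1}-1)\sigma)_+$ be the unit sphere with a disjoint basepoint, and put $R_\infty=S^0$. (These are topological counterparts of the Rost motives over $\R$ \cite{Ro}.) The class $u^{2^i}$ lifts to $MU^\star(R_i)$, because $R_i$ is a free complex of dimension $2^{i+1}-2$. Using this class and Atiyah duality we obtain, for finite $i$, equivalences
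\begin{equation}\label{period}
S^{2^i(1-\sigma)}\smsh R_i\smsh K\simeq R_i\smsh K\simeq F(R_i,S^{(2^i-1)\rho}\smsh K),
\end{equation}
natural in the $MU$-module $K$.

\begin{lem}\label{even}
Let $0\le r,i,i'\le\infty$, and let $p<2^{r+1}$ be an integer. Then
\[
\BP{r}^{p\rho+1}(R_i\smsh R_{i'})=0
\]
unless $r$ is finite, $p=2^{r+1}-1$ and $\min(i,i')\ge r+2$. For $p=2^{r+1}-1$ and $i\ge r+2$, the group $\BP{r}^{p\rho+1}(R_i)$ has order two. Its generator is the image of
\[
\omega_r=a^{2^{r+2}-1}u^{-2^{r+1}}\in\BP{r}^\star(S^0),
\]
and it has non-zero reduction to $H$.
\end{lem}

\begin{proof}
Say that the degree $b\rho+c\sigma$ has {\it type} $c$. The monomial $a^hu^Nv^I$ has type $h+2N$. For a monomial of the second kind, the type is congruent modulo $2^{e+2}$ to a number in $[0,2^{e+1}-2]$. Hence it is neither $-1$ nor $-1-2^{i+1}$.

The degree $V=p\rho+1$ has type $-1$. A monomial of this degree must therefore have $h=-1-2N$ and $p+1=-N$, with $-N$ a positive multiple of $2^{r+1}$. So $\omega_r$ is the only possibility.

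For finite $i$ put $L=2^{i+1}-1$, and consider the cofiber sequence $R_i\to S^0\to S^{L\sigma}$. The degree $V+1-L\sigma$ has type $-1-2^{i+1}$, so $a^L$ is injective in that degree. It follows that $\BP{r}^V(S^0)\to\BP{r}^V(R_i)$ is onto. The image of $\omega_r$ is zero if $i\le r+1$, since $a^L=0$ on $R_i$. Otherwise it is non-zero in $H^\star(R_i)$.

Finally, let $i\le i'<\infty$. The fiber of $R_i\smsh R_{i'}\to R_i$ is $R_i\smsh S^{(2^{i'+1}-1)\sigma-1}$. By \eqref{period}, its cohomology in degree $V$ is that of $R_i$ in degree $V-(2^{i'}-1)\rho$. The statement for products follows.
\end{proof}

A {\it test spectrum} is a spectrum $W=S^{p\rho}\smsh R_i$ with $p\ge0$. Its {\it weight} is $|W|=p+2^i-1$ if $i$ is finite, and $|W|=p$ if $i=\infty$. By \eqref{period},
\begin{equation}\label{dual}
[X,W\smsh K]\cong K^{|W|\rho}(R_i\smsh X).
\end{equation}

\begin{lem}\label{vanish}
If $q'$ is a tail of $d$ and $W$ is a test spectrum, then $\Pi_{2q'}(W\smsh MU)=0$.
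\end{lem}

\begin{proof}
Let $q'$ be the remainder modulo $2^c$. The cofiber of $R_c\to S^0$ is $2q'$-connective, so it is enough to treat $R_c\smsh W\smsh MU$. Since $R_c$ is finite and free, homotopy orbits agree with homotopy fixed points, and the group in question is
\[
[S^{q'\rho-1+(d-q')(1-\sigma)},\,R_c\smsh W\smsh MU].
\]
As $2^c$ divides $d-q'$, we may delete the term $(d-q')(1-\sigma)$ by \eqref{period}. The group then vanishes by duality and the case $r=\infty$ of Lemma \ref{even}.
\end{proof}

\subsection*{The Wilson property}

\begin{defn}
A spectrum $A$ has the {\it Wilson property} if, for all $r\ge-1$ and all test spectra $W$ with $|W|<2^{r+1}$, every map $A\to W\smsh\BP{r}$ lifts to $W\smsh\BP{r+1}$.
\end{defn}

Such a map then lifts to $W\smsh BP$ by iteration, and hence to $W\smsh MU$. By \eqref{bock}, the obstruction to the lift in the definition is a map from $A$ to
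\begin{equation}\label{obs}
O_r(W)=S^{(2^{r+1}-1)\rho+1}\smsh W\smsh\BP{r+1}.
\end{equation}

The next result is a Borel equivariant form of Wilson's theorem. The genuinely equivariant Wilson spaces of $MU$ have been studied by Hill and Hopkins \cite{HiHo}.

\begin{prop}\label{wilson}
Spacelike spectra have the Wilson property.
\end{prop}

\begin{proof}
The property depends only on the module $MU\smsh A$. By \eqref{dual}, it suffices to lift classes in $\BP{r}^{p\rho}(Z)$, where $Z$ is a $G$-space and $0\le p<2^{r+1}$. For $r=-1$ such a class is a locally constant function, and it lifts. For $r\ge0$ we use the universal example $Y=\Omega^\infty(S^{p\rho}\smsh\BP{r})$.

Wilson \cite{Wi} proved that $\Omega^\infty\Sigma^kBP\to\Omega^\infty\Sigma^k\BP{r}$ has a non-equivariant section when $k\le2(2^{r+1}-1)$. This applies to $k=2p$. By Ravenel and Wilson \cite{RW}, the homology of the even spaces of $BP$ is generated as a Hopf ring by the components and the classes coming from the orientation of $\mathbb CP^\infty$. Consequently $H_*(Y;\mathbb F_2)$ is spanned by the images of maps from products of copies of $\mathbb CP^\infty$, given by polynomials in the first Chern classes with coefficients in $BP_*$. These maps are equivariant for conjugation.

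We may therefore choose equivariant maps $S^{k\rho}\to MU\smsh Y_+$, $k\ge0$, which represent a basis of $H_*(Y;\mathbb F_2)$. They exhibit $MU\smsh Y_+$ as the completed wedge of the modules $S^{k\rho}\smsh MU$. The obstruction thus lies in a product of groups $\BP{r+1}^{(p+2^{r+1}-1-k)\rho+1}(S^0)$. These vanish by Lemma \ref{even}, because $p+2^{r+1}-1-k<2^{r+2}-1$.
\end{proof}

\subsection*{The inductive step}
We shall kill infinitely many cohomology classes at once. To do so we work in the stable $\infty$-category of pro-objects in spectra whose total homotopy is a finite $2$-group. A complete spectrum $X$ of finite type is the limit of a tower $\{X_k\}$ of such spectra, and this gives a fully faithful exact embedding.

The category has all products, and a map from a product to $X_k$ factors through finitely many factors. We extend $\Pi_\lambda$ by taking the homotopy limit of the homotopy orbits. It then has long exact sequences and preserves products. The Wilson property makes sense for pro-objects, and it still provides lifts to $MU$. A pro-object $A$ is {\it $k$-connective} if $H^b(A)=0$ for $b<k$. In that case $\tau_{<k}A$ is trivial, so $\Pi_k(A)=0$.

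\begin{prop}\label{step}
Let $A$ be a $0$-connective pro-object with the Wilson property. Then there is a fiber sequence $A'\to A\to P$ such that
\begin{itemize}
\item $P$ is a product of spectra $W\smsh MU$, with $W$ a test spectrum;
\item $A'$ is $1$-connective;
\item $[A',S^\sigma\smsh O_r(W)]=0$ whenever $r\ge-1$ and $|W|<2^{r+1}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $V_i\subset H^0(A)$ be the image of $[A,R_i\smsh MU]$ under $R_i\smsh MU\to H$. These subspaces increase with $i$, and $V_\infty=H^0(A)$ by the Wilson property. Choose a basis $\{y_\beta\}$ of $H^0(A)$ containing a basis of each $V_i$. Let $i_\beta$ be the least index with $y_\beta\in V_{i_\beta}$, and choose a lift $A\to R_{i_\beta}\smsh MU$ of $y_\beta$. The components of $A\to P$ are these lifts, together with one representative of {\it every} homotopy class $A\to S^{p\rho}\smsh R_i\smsh MU$ with $p\ge1$.

The factors with $p\ge1$ are $2$-connective. So $H^0(P)\to H^0(A)$ is an isomorphism. The group $H^1(P)$ has a basis mapping to the classes $wy_\beta$ with $i_\beta\ge1$, where $w$ generates $H^1(BG;\mathbb F_2)$. If $y\in H^0(A)$ and $wy=0$, then $y$ lifts to $R_0\smsh H$. Since $|R_0|=0$, this gives $y\in V_0$. Hence $H^1(P)\to H^1(A)$ is injective, and $A'$ is $1$-connective.

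Now put $X=S^\sigma\smsh O_r(W)=S^{2^{r+1}\rho}\smsh W\smsh\BP{r+1}$, and consider the exact sequence
\begin{equation}\label{les}
[P,X]\to[A,X]\to[A',X]\to[P,\Sigma X]\to[A,\Sigma X].
\end{equation}
The test spectrum $S^{2^{r+1}\rho}\smsh W$ has weight less than $2^{r+2}$. So each map $A\to X$ lifts to one of the components of $A\to P$, and the first map of \eqref{les} is onto. It remains to show that the last is injective.

For a factor $W'\smsh MU$ of $P$, the group $[W'\smsh MU,\Sigma X]$ is the product of the groups $[S^{k\rho}\smsh W',\Sigma X]$ over the cells of $MU$. By \eqref{dual} and Lemma \ref{even}, these vanish unless
\[
W=S^{(2^{r+1}-1)\rho},\qquad k=0,\qquad W'=R_{i_\beta}\ \text{ with }\ i_\beta\ge r+3.
\]
In that case the group is generated by $\omega_{r+1}$.

The group $[P,\Sigma X]$ is the direct sum of these groups. To see this, note that for each $b$ the tower $\{[P,\Sigma^bX_k]\}_k$ is the direct sum of the corresponding towers of finite groups for the factors. These are uniformly Mittag-Leffler: at a given stage only finitely many values of $p$ contribute, and for large $i$ the tower for $R_\infty$ maps isomorphically to that for $R_i$ through any prescribed stage. So there is no $\lim^1$ term. The limit is the direct sum because the surviving classes are all detected in $H$.

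Suppose that the last map of \eqref{les} has a kernel. Then there is a non-empty finite sum $y$ of basis elements with $i_\beta\ge r+3$, with a lift $\tilde y\in MU^0(A)$, such that $\tilde y\,\omega_{r+1}=0$. This says that $\tilde y\,u^{-2^{r+2}}\in\BP{r+1}^\star(A)$ is annihilated by $a^{2^{r+3}-1}$. It therefore lifts to a map
\[
A\to S^{2^{r+2}(1-\sigma)}\smsh R_{r+2}\smsh\BP{r+1}\simeq R_{r+2}\smsh\BP{r+1},
\]
whose image in $H^0(A)$ is $y$. Since $|R_{r+2}|<2^{r+2}$, this map lifts to $R_{r+2}\smsh MU$. Thus $y\in V_{r+2}$, contrary to the choice of basis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
We construct pro-objects $A_t\to Q_t$ such that $S^{-t\sigma}\smsh A_t$ is $0$-connective with the Wilson property, and such that $x_t$ lifts to $\Pi_{\lambda_t}(A_t)$. By Proposition \ref{wilson} we may start with $A_0=Q_0$.

Given $A_t$, Proposition \ref{step} provides a fiber sequence
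\[
A'_t\to A_t\to S^{t\sigma}\smsh P
\]
with $A'_t$ being $(t+1)$-connective. We have $\Pi_{\lambda_t}(S^{t\sigma}\smsh P)=\Pi_{2q_t}(P)=0$ by Lemma \ref{vanish}, so $x_t$ lifts to $A'_t$.

If $t<j-1$, let $A_{t+1}$ be the homotopy pullback of $A'_t\to Q_t\leftarrow Q_{t+1}$. The compatibility of $x_t$ and $x_{t+1}$ shows that $x_{t+1}$ lifts to it. There is a fiber sequence
\[
S^{(t+1)\sigma}\smsh Z\to A_{t+1}\to A'_t
\]
with $Z$ spacelike, so $A_{t+1}$ is $(t+1)$-connective. Consider an obstruction $A_{t+1}\to S^{(t+1)\sigma}\smsh O_r(W)$ to the Wilson property of $S^{-(t+1)\sigma}\smsh A_{t+1}$. It vanishes on the fiber by Proposition \ref{wilson}, so it factors through $A'_t$. It is then zero by the last assertion of Proposition \ref{step}. This completes the induction.

In the end $x_{j-1}$ lifts to $A'_{j-1}$, which is $j$-connective. Hence its restriction to $\Pi_j$ is zero. The last statement of the theorem is the case of a constant tower.
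\end{proof}

\section{Proof of Theorem \ref{C}}

Let $M$ be a closed smooth $n$-manifold, and let $\nu$ be a normal bundle for $M$, of rank $l$. From now on $d=n+1$. The group $G$ acts on $M\times M$ and on $\nu\times\nu$ by switching factors. Define the relative Thom spectrum
\[
C=S^{-l\rho}\smsh(M\times M,\Delta)^{\nu\times\nu}.
\]
It is finite, free and $0$-connective.

Let $F$ be the complement of an invariant open tubular neighborhood of the diagonal $\Delta$. Atiyah duality identifies the dual of $F_+$ with $S^{-n\rho}\smsh C$. Hence
\[
[F_+,S^{m\sigma}]\cong\pi_n\bigl((S^{(m-n)\sigma}\smsh C)_{hG}\bigr).
\]
For $m\ge0$, the stable cohomotopy Euler class $a^m\colon F_+\to S^0\to S^{m\sigma}$ thus defines an element
\[
e_\lambda\in\Pi_\lambda(C),\qquad\lambda=2n+1-m.
\]
Each $e_\lambda$ is the restriction of $e_{2n+1}$.

\begin{lem}\label{haef}
If $2j+1\le n$ and $e_j=0$, then $M$ embeds smoothly in $\R^{2n+1-j}$.
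\end{lem}

\begin{proof}
Put $m=2n+1-j$, so that $2m\ge3(n+1)$. The map $a$ is null on underlying spectra, so it induces zero on the homotopy groups of homotopy orbits once $2$ is inverted. The Euler class is therefore $2$-power torsion in a finitely generated group, and nothing is lost by localizing or completing.

So the stable Euler class of the $m$-plane bundle $F\times_Gm\sigma$ over $F/G$ vanishes. Since $2n<2m-2$, this bundle has a nowhere zero section \cite[\S2]{Cr}. Equivalently, there is an equivariant map $M\times M\setminus\Delta\to S^{m-1}$. By Haefliger \cite{Ha}, the existence of such a map implies that $M$ embeds smoothly in $\R^m$ when $2m\ge3(n+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Choose $\nu$ to be complex. Then $\nu\times\bar\nu$, with the switch involution, is a Real vector bundle of complex rank $l$. By the Thom isomorphism, $C$ is spacelike.

Let $q$ be obtained from $n+1$ by deleting its leading one. Then $2q\le n$, and $\alpha(q)=\alpha(n)$ because $n$ is even. Theorem \ref{D} shows that $e_{\alpha(n)}$, being the restriction of $e_{2q}$, is zero. If $\alpha(n)\ge2$, then $2\alpha(n)<2q\le n$ and Lemma \ref{haef} applies. If $\alpha(n)=1$, we use Whitney's theorem.
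\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}

Both theorems are consequences of the following statement.

\begin{thm}\label{main}
Let $q>0$ be a tail of $n+1$ with $10q\le n$. Then every closed smooth $n$-manifold embeds smoothly in $\R^{2n+1-\alpha(q)}$.
\end{thm}

For Theorem \ref{A}, take $q=n+1-2^N$. Then $\alpha(q)=\alpha(n)$, and the condition $10q\le n$ is the assumed upper bound on $n$. For Theorem \ref{B}, delete the four leading ones of $n+1$. Each deletion more than halves the number, so $16q\le n$, and $\alpha(q)=\alpha(n+1)-4$. For even $n$ this is $\alpha(n)-3$. (If $\alpha(n+1)\le4$, Whitney's theorem suffices.)

\subsection*{The obstruction to a Real structure}
Let $\gamma$ be the universal bundle over $B=BO(l)$. Let $E\to B\times B$ be the bundle of orthogonal complex structures on $\gamma\times\gamma$, with fiber $O(2l)/U(l)$. If $T$ denotes the switch map, let $G$ act on $E$ by $I\mapsto-TIT^{-1}$. The pullback of $\gamma\times\gamma$ to $E$ is then a Real vector bundle. Over the diagonal, $E$ has the equivariant section $I(v,v')=(-v',v)$.

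Let $\cal F$ be the fiberwise suspension spectrum of $E$ with a disjoint section. Define $\cal D$ by the cofiber sequence of parametrized spectra over $B\times B$
\[
\cal F\to\bS\xrightarrow{\ \epsilon\ }\cal D.
\]
Thus $\cal D$ is the suspension spectrum of the fiberwise unreduced suspension of $E$. It is $1$-connective, and $\epsilon$ is null over the diagonal.

\begin{lem}\label{koszul}
For every $k\ge0$, the map $a^k\epsilon\colon S^{-k\sigma}\to H\smsh\cal D$ factors through a $(k(k+1)+1)$-connective parametrized spectrum.
\end{lem}

\begin{proof}
The Borel construction of $E$ is pulled back from the fibration
\[
BU(l)_{hG}\to\Gamma=BO(2l)\times BG.
\]
In ordinary mod $2$ cohomology, $w_{2i}$ restricts to $c_i$ on $BU(l)$. So the cohomology of $BU(l)_{hG}$ is polynomial on $w,w_2,w_4,\dots,w_{2l}$. It is the quotient of $H^*(\Gamma;\mathbb F_2)$ by a regular sequence of elements of degrees $1,3,\dots,2l-1$.

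We realize the Koszul resolution of this quotient. For a parametrized $H$-module $\cal M$ over $\Gamma$, the classes of module maps $\cal M\to\Sigma^*H$ form a module $h^*(\cal M)$ over $H^*(\Gamma;\mathbb F_2)$. Start with $\cal M_0=H\smsh\cal F$, for which this module is the cohomology of $BU(l)_{hG}$. Inductively form fiber sequences
\[
\cal M_{k+1}\to\cal M_k\to\cal K_k,
\]
where $\cal K_k$ is a constant wedge of suspensions of $H$ realizing the $k$-th Koszul module, shifted down by $k$, and $h^*(\cal K_k)\to h^*(\cal M_k)$ is onto. Then $\cal K_0=H$ and $\Sigma\cal M_1=H\smsh\cal D$. We have $h^*(\cal M_{l+1})=0$, so $\cal M_{l+1}$ is trivial, as $\pi_1\Gamma$ is a finite $2$-group. Since $\cal K_k$ is $k(k-1)$-connective, so is $\cal M_k$. The $\cal K_k$ have $2^l$ summands in all, and this is the dimension of $H_*(O(2l)/U(l);\mathbb F_2)$. Hence $\cal M_k\to\cal K_k$ is onto on the homotopy groups of the fibers.

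Pull everything back to $(B\times B)_{hG}$. We claim that over the diagonal $B\times BG$, each map $\cal M_{k+1}\to\cal M_k$ is split injective. The section of $E$ gives a retraction $\cal M_0\to\cal M_1$ there. Composing it with $\cal M_1\to\cal K_1$ gives classes on the total space which restrict, on the fiber, to the cohomology suspensions of the regular sequence. These generate the algebra $H^*(O(2l)/U(l);\mathbb F_2)$, by the Eilenberg--Moore spectral sequence. By the Leray--Hirsch theorem, $\cal M_0$ is constant over the diagonal. A map between constant modules which is onto on homotopy groups is an equivalence on a suitable summand. So it splits and has constant fiber. The claim follows by induction.

Now let $x$ be a cohomology class of $(B\times B)_{hG}$ with coefficients in $\cal M_k$ which vanishes on the diagonal. The kernel of
\[
H^*((B\times B)_{hG};\mathbb F_2)\to H^*(B\times BG;\mathbb F_2)
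\]
consists of transfers \cite[Chap.~VII]{SE}, so it is annihilated by $a$. Therefore $ax$ has zero image in $\cal K_k$ and lifts to $\cal M_{k+1}$. By the claim, the lift again vanishes on the diagonal. Applying this $k$ times to $\epsilon$, we find that $a^k\epsilon$ lifts to $\Sigma\cal M_{k+1}$.
\end{proof}

\begin{prop}\label{euler}
Let $r\ge0$ and $\lambda\le2^{r+2}-2$. There is an integer $0\le L\le\frac92\cdot2^r$ such that
\[
a^L\epsilon\colon S^{-L\sigma}\to\tau_{<\lambda}(MU\smsh\cal D)
\]
is null over $B\times B$.
\end{prop}

\begin{proof}
Since $a^{2^{i+1}-1}v_i=0$, multiplication by $a^{2^{i+1}-1}$ on $\BP{i}$ factors through $\BP{i-1}$. Composing these factorizations for $0\le i\le r$ gives a map
\[
\delta\colon H\to S^{\ell\sigma}\smsh\BP{r},\qquad\ell=2^{r+2}-r-3,
\]
which carries the unit to $a^\ell$. We have $\tau_{<\lambda}(\BP{r}\smsh\cal D)=\tau_{<\lambda}(BP\smsh\cal D)$. So $\delta$ and the inclusion $BP\to MU$ induce a map
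\[
H\smsh\cal D\to S^{\ell\sigma}\smsh\tau_{<\lambda}(MU\smsh\cal D)
\]
carrying $a^k\epsilon$ to $a^{k+\ell}\epsilon$. The target has homotopy only below degree $\lambda+\ell$. By Lemma \ref{koszul}, we may take $L=k+\ell$ whenever $k(k+1)+1\ge\lambda+\ell$.

If $r=0$, take $k=1$, so that $L=2$. If $r\ge1$, take $k=2^{r-1}+r+3$. Then $L=\frac92\cdot2^r$, and $k^2\ge(2^{r-1}+4)^2\ge2^{r+3}>\lambda+\ell$.
\end{proof}

Pull back along the classifying map $M\times M\to B\times B$. For a parametrized spectrum $\cal X$ over $M\times M$, let $C(\cal X)$ be the homology spectrum of $(M\times M,\Delta)$ with coefficients in $S^{\nu\times\nu-l\rho}\smsh\cal X$. This functor is exact, preserves connectivity, and commutes with smashing with constant spectra. We have $C(\bS)=C$. Moreover,
\begin{equation}\label{spacelike}
C(\cal F\smsh\cal D^i)\ \text{ is spacelike for every } i\ge0.
\end{equation}
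Indeed, it is the Thom spectrum of $\nu\times\nu-l\rho$ over a pair of $G$-spaces mapping to $E$, where the Real Thom isomorphism applies.

\subsection*{A modified Adams tower}
Each application of Proposition \ref{euler} raises Adams--Novikov filtration by one but introduces a factor of $\cal D$. These two effects cancel in the hypothesis of Theorem \ref{D}. We obtain a net gain from the vanishing of the fourth stable stem. Put
\[
m(s)=s+\lfloor s/4\rfloor,
\]
and let $U$ be the fiber of the unit $\bS\to MU$.

\begin{lem}\label{tower}
There is a tower $\dots\to\bS_1\to\bS_0=\bS$, receiving a map over $\bS$ from the Adams tower $\{U^s\}$, such that $\bS_s$ is $m(s)$-connective and $S^{-m(s)\sigma}\smsh(\bS_s/\bS_{s+1})$ is spacelike.
\end{lem}

\begin{proof}
The cells of $U$ are $S^{k\rho-1}=S^{\sigma+(k-1)\rho}$ with $k\ge1$, so $S^{-\sigma}\smsh U$ is spacelike. The cells of $U^4$ are $S^{4\sigma+k\rho}$ with $k\ge0$, and exactly one has $k=0$. The composite $S^{4\sigma}\to U^4\to\bS$ extends over $S^{5\sigma}$, since the obstruction lies in $[G_+\smsh S^4,\bS]=\pi_4^{\rm st}=0$. So the homotopy pushout
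\[
J=U^4\cup_{S^{4\sigma}}S^{5\sigma}
\]
maps to $\bS$. The module $MU\smsh J$ is free on $S^{5\sigma}$ and on cells $S^{4\sigma+k\rho}=S^{5\sigma}\smsh S^{1+(k-1)\rho}$ with $k\ge1$. Thus $J$ is $5$-connective and $S^{-5\sigma}\smsh J$ is spacelike.

Put $U_0=\bS$, and $U_i=U^i\cup_{U^4}J$ for $1\le i\le4$, so that $U_4=J$. Then $U_i$ is $i$-connective, and $U_i/U_{i+1}=U^i\smsh MU$ for $1\le i\le3$. The quotient $U_0/U_1$ is the cofiber of a map $G_+\smsh S^5\to MU$. This map is null because $\pi_5MU=0$, so $U_0/U_1$ is spacelike. Now define $\bS_{4g+i}=J^g\smsh U_i$ for $0\le i\le3$.
\end{proof}

For a tower of spectra $\dots\to X_1\to X_0$ which is eventually trivial, let $\cal Y(X)$ be the homotopy limit of the zigzag
\begin{equation}\label{zigzag}
X_0\xrightarrow{\epsilon}X_0\smsh\cal D\leftarrow X_1\smsh\cal D\xrightarrow{\epsilon}X_1\smsh\cal D^2\leftarrow X_2\smsh\cal D^2\to\cdots .
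\end{equation}
This is an exact functor of the tower. For $t\ge-1$ and $i\ge0$, let $s(t,i)$ be the least $s\ge i$ with $m(s)>t+i$. Define
\[
X^t_i=\bS_i/\bS_{s(t,i)},\qquad Q_t=C(\cal Y(X^t)).
\]
Note that $X_i^t$ is trivial for $i\ge4t+4$. In particular $Q_{-1}=*$.

\begin{lem}\label{layers}
The fiber of $Q_t\to Q_{t-1}$ is the smash product of $S^{t\sigma}$ with a spacelike spectrum.
\end{lem}

\begin{proof}
The fiber of $X^t\to X^{t-1}$ is the tower $\Lambda_i=\bS_{s(t-1,i)}/\bS_{s(t,i)}$. Its structure maps are null, because $s(t-1,i+1)\ge s(t,i)$. So the leftward maps in \eqref{zigzag} are null for this tower, and the fiber in question is the finite wedge
\[
\bigvee_i\ \Lambda_i\smsh C(\cal F\smsh\cal D^i).
\]
As $m$ is strictly increasing, $\Lambda_i$ is either trivial or equal to $\bS_s/\bS_{s+1}$ with $m(s)=t+i$. The result follows from Lemma \ref{tower} and \eqref{spacelike}, since $S^{i\sigma}$ is spacelike.
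\end{proof}

\subsection*{Lifting the embedding obstruction}
Let $\cal N_1,\dots,\cal N_b$ be $0$-connective parametrized spectra, each equipped with a map to $\cal D$. Define $\cal Z(\cal N_1,\dots,\cal N_b)\to\bS$ recursively. For the empty list it is $\bS$. In general it is the homotopy pullback of
\[
\bS\xrightarrow{\ \epsilon\ }\cal D\longleftarrow\cal N_1\smsh\cal Z(\cal N_2,\dots,\cal N_b),
\]
with its projection to the left-hand term. The following properties hold by induction on $b$.
\begin{enumerate}
\item[(a)] $\cal Z(\cal N_1,\dots,\cal N_b)$ is $0$-connective, and it maps naturally to the value of $\cal Z$ on any initial segment of the list.
\item[(b)] If $a^{L_i}\epsilon$ lifts to $\cal N_i$ for each $i$, and $L=\sum L_i$, then $a^L\colon S^{-L\sigma}\to\bS$ lifts to $\cal Z(\cal N_1,\dots,\cal N_b)$.
\item[(c)] A map $\cal N_i'\to\cal N_i$ over $\cal D$ with cofiber $\cal T$ induces a map on $\cal Z$ with cofiber
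\[
\cal N_1\smsh\dots\smsh\cal N_{i-1}\smsh\cal T\smsh\cal Z(\cal N_{i+1},\dots,\cal N_b).
\]
\item[(d)] If every $\cal N_i$ is $U\smsh\cal D$, then $\cal Z$ is the homotopy limit of the part of \eqref{zigzag} for the tower $\{U^i\}$ which ends at $U^b\smsh\cal D^b$.
\end{enumerate}
For (b), smash the lift of $a^{L_1}\epsilon$ with the lift already constructed for the rest of the list.

\begin{proof}[Proof of Theorem \ref{main}]
Let $j=\alpha(q)$, and let $q_t$ and $\lambda_t$ be as in Theorem \ref{D}. Let $2^{r_t}$ be the leading binary term of $q_t$, so that $\sum_t2^{r_t}=q$ and $2q_t\le2^{r_t+2}-2$. Let $\cal N(t)$ be the fiber of
\[
\cal D\to\tau_{<2q_t}(MU\smsh\cal D).
\]
There is a map $U\smsh\cal D\to\cal N(t)$ over $\cal D$ whose cofiber is $\tau_{\ge2q_t}(MU\smsh\cal D)$.

Form the list consisting of four copies of $\cal N(0)$, then four copies of $\cal N(1)$, and so on up to $\cal N(j-1)$. For $-1\le t<j$, let $\cal Z_t$ be the value of $\cal Z$ on this list after its first $4t+4$ entries have been replaced by $U\smsh\cal D$. We obtain maps
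\[
\cal Z_{j-1}\to\dots\to\cal Z_0\to\cal Z_{-1}\to\bS.
\]

By Proposition \ref{euler} and (b), the map $a^L$ lifts to $S^{-L\sigma}\to\cal Z_{-1}$ for some
\[
L\le4\cdot\tfrac92\sum_t2^{r_t}=18q.
\]
This lift carries $e_{2n+1}$ to a class in $\Pi_{2n+1-L}(C(\cal Z_{-1}))$ lying over $e_{2n+1-L}$. The hypothesis $10q\le n$ gives $2n+1-L\ge2q=\lambda_0$. By restriction we obtain a class $z_{-1}\in\Pi_{\lambda_0}(C(\cal Z_{-1}))$ lying over $e_{\lambda_0}$.

To pass from $\cal Z_{t-1}$ to $\cal Z_t$ we replace four entries. Each is preceded by at least $4t$ copies of the $2$-connective spectrum $U\smsh\cal D$. By (c), the cofiber of $\cal Z_t\to\cal Z_{t-1}$ is $(2q_t+8t)$-connective, and hence $\lambda_t$-connective. So we may successively choose
\[
z_t\in\Pi_{\lambda_t}(C(\cal Z_t)),\qquad 0\le t<j,
\]
with $z_t$ lifting the restriction of $z_{t-1}$.

Recall that $X^t_i$ is trivial for $i\ge4t+4$. By (a) and (d), the maps of towers $U^i\to\bS_i\to X^t_i$ induce maps $\cal Z_t\to\cal Y(X^t)$, compatibly as $t$ varies. Let $x_t\in\Pi_{\lambda_t}(Q_t)$ be the image of $z_t$. By Lemma \ref{layers}, these classes satisfy the hypotheses of Theorem \ref{D}. Therefore $x_{j-1}$ restricts to zero in $\Pi_j(Q_{j-1})$.

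Projection to the first term of \eqref{zigzag} gives a map
\[
Q_{j-1}\to C\smsh(\bS/\bS_s),\qquad s=s(j-1,0),
\]
which carries this restriction to the image of $e_j$. Since $m(s)\ge j$, we have $\Pi_j(C\smsh\bS_s)=0$. It follows that $e_j=0$. Finally $2j+1\le10q\le n$, so $M$ embeds in $\R^{2n+1-j}$ by Lemma \ref{haef}.
\end{proof}

\end{document}
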